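\documentclass{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Defn}[thm]{Definition}
\newenvironment{defn}{\begin{Defn}\rm}{\end{Defn}}
\newcommand{\Punkt}{\nopagebreak\hspace*{\fill}$\Box$\medskip\par}
\newenvironment{proof}{{\noindent\bf Proof.}}{\Punkt}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\bO}{{\mathbb O}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cV}{{\cal V}}
\newcommand{\one}{{\bf 1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\sbull}{{\scriptscriptstyle\bullet}}
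\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\car}{char}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\begin{center}
{\bf\Large Fixed points over valued fields:\\[1mm]
smooth conjugacy without hyperbolicity\\[2mm]
and linearization without Bruno's condition}\vspace{4mm}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
Over a non-archimedean local field of characteristic $0$, we show that a germ of a $C^\infty$-diffeomorphism is determined by its Taylor series, up to smooth conjugacy, if and only if its iterates satisfy a \L ojasiewicz inequality. Thus all non-resonant germs are smoothly linearizable, with no hyperbolicity or Diophantine hypothesis. For analytic germs over complete valued fields, we obtain a linearization criterion which contains Bruno's. It shows that Bruno's condition is not necessary in any dimension $n\geq 2$, over $\C$ as well as over $\Q_p$.
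\end{abstract}

\section*{Introduction}
The classification of diffeomorphisms near a fixed point has been studied in several categories. Over $\R$, Sternberg \cite{Ste} and Chen \cite{Che} proved that a hyperbolic $C^\infty$-germ is determined by its Taylor series up to smooth conjugacy (see \cite{Tak} for partially hyperbolic germs). Hyperbolicity cannot be omitted, as a flat perturbation of an irrational rotation of the plane can be attracting. Over $\C$, analytic germs with eigenvalues of modulus $1$ can be linearized under the arithmetic conditions of Siegel \cite{Sie} and Bruno \cite{Bru}. Yoccoz \cite{Yoc} proved that Bruno's condition is necessary in dimension one. To our knowledge, its necessity in higher dimensions has remained open (cf.\ \cite{Mar}, \cite{MaY} for this circle of problems).

Over general valued fields, local dynamics was a principal motivation for Gl\"ockner's inverse and implicit function theorems \cite{FIN}, which are based on the calculus of \cite{BGN}. Invariant manifolds \cite{INV} and H\"older linearizations of hyperbolic fixed points \cite{GRO} are now available. The finer results known to us concern analytic germs. Herman and Yoccoz \cite{HaY} carried Siegel's theorem over to ultrametric fields and showed that $p$-adic linearizations can diverge in dimension two. Lindahl \cite{Lin} found divergence in dimension one in positive characteristic. For one-dimensional $p$-adic germs tangent to the identity, see \cite{Riv} and \cite{JaS}.

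Our first main result (Theorem~\ref{main}) says exactly when the smooth classification of a $p$-adic germ reduces to the formal one.\\[3mm]
{\bf Smooth Conjugacy Theorem.}
\emph{Let $\K$ be a non-archimedean local field of characteristic $0$ and $f$ be a germ of a $C^\infty$-diffeomorphism of $\K^n$ fixing $0$. The following are equivalent:}
\begin{itemize}
\item[(a)] \emph{For each $m\in\N$, there are $c,N>0$ with $|f^m(x)-x|\geq c|x|^N$ near $0$.}
\item[(b)] \emph{Each smooth germ which is formally conjugate to $f$ is smoothly conjugate to $f$.}
\end{itemize}

In the analytic category, small divisors do matter. We attach a quantity $S(\lambda)\in[0,\infty]$ to $\lambda=(\lambda_1,\ldots,\lambda_n)$ which takes into account the \emph{directions} of the multi-indices producing small divisors (Definition~\ref{defS}). Our second main result is Theorem~\ref{analytic}.\\[3mm]
{\bf Analytic Linearization Theorem.}
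\emph{Let $\K$ be a complete valued field and $\lambda\in\K^n$ be non-resonant, with all $|\lambda_i|=1$. If $S(\lambda)<\infty$, then every analytic germ with linear part $\diag(\lambda)$ is analytically linearizable. Bruno's condition implies $S(\lambda)<\infty$. For $\K=\C$ or $\Q_p$ and each $n\geq2$, the converse implication is false.}\\[3mm]
We do not decide whether $S(\lambda)<\infty$ is itself necessary.\\[3mm]
{\bf Applications.} Let $\K$ be a finite extension of $\Q_p$.
\begin{itemize}
\item Condition (a) holds, with $N=1$, if no eigenvalue of $f'(0)$ is a root of unity. For such germs over $\K$, smooth and formal conjugacy coincide.
\item A germ with non-resonant eigenvalues is formally linearizable, and none of its eigenvalues is a root of unity. Over $\K$, it is therefore $C^\infty$-linearizable. This includes analytic germs whose linearizing series diverges.
\item If $n=1$, then (a) holds precisely when the Taylor series of $f$ has infinite order under composition.
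\item Yoccoz's theorem does not extend to $\C^n$ for $n\geq 2$: there are linear maps violating Bruno's condition all of whose holomorphic perturbations of higher order are linearizable.
\end{itemize}

Several of our tools are classical. We use the graph transform, the splitting of flat remainders from \cite{Ste} and \cite{Tak}, Nelson's wave operators \cite{Nel}, and an iteration with rapidly decreasing scales in the spirit of \cite{Mos}. The behaviour of $p$-power iterates in Lemma~\ref{iso}\,(b) is familiar for analytic maps (\cite{Riv}, \cite{Poo}). Tree expansions and the counting of small divisors by scales go back to \cite{Sie}, \cite{Bru} and \cite{Gal} (see \cite{Car} for valued fields). The new ingredients are the solution of the cohomological equation over a smooth isometry, and a martingale estimate for small divisors.\\[3mm]
{\bf Structure of the article.} Section~\ref{secprel} provides estimates for smooth maps. Section~\ref{seccoh} deals with isometries, and Section~\ref{secsmooth} with general smooth germs. Section~\ref{secan} treats analytic germs and can be read independently. Appendix~\ref{app} shows that the Smooth Conjugacy Theorem fails over every local field of positive characteristic.

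\section{Preliminaries and basic estimates}\label{secprel}
In Sections \ref{secprel}--\ref{secsmooth}, $\K$ is a non-archimedean local field with valuation ring $\bO$, uniformizer $\pi$ and residue characteristic $p$. We use the maximum norm $|.|$ on $\K^n$. Radii $r,s,\rho$ lie in $|\K^\times|\,\cap\,]0,1]$. An \emph{$r$-ball} is a set $a+\ve\bO^n$ with $|\ve|=r$. The \emph{Gauss norm} $|P|$ of a polynomial is the largest absolute value of its coefficients.

Smoothness is understood as in \cite{BGN} and \cite{FIN}: a continuous map $u$ is $C^{k+1}$ if
\[
u^{[1]}(x,y,t):=\frac{u(x+ty)-u(x)}{t}
\]
extends to a $C^k$-map across $t=0$. We use the inverse function theorem \cite[Theorem~5.1]{FIN} without further mention.

\subsection*{Norms on spaces of smooth maps}
\begin{defn}
For smooth $u\colon\bO^n\to\K^d$, let $\|u\|_0:=\sup|u|$ and
\[
\|u\|_{k+1}:=\max\big\{\|u\|_0,\ \|u^{[1]}|_{\bO^{2n+1}}\|_k\big\}.
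\]
For $r=|\ve|$, we also set
\[
\|u\|_{k,r}:=\sup_a\|u(a+\ve\,\sbull)\|_k,\qquad
[u]_{k,r}:=r^{-1}\sup_a\|u(a+\ve\,\sbull)-u(a)\|_k ,
\]
where $a$ runs through the domain of $u$. These two expressions make sense on any union of $r$-balls. A set of smooth maps is \emph{bounded} if each $\|.\|_k$ is bounded on it.
\end{defn}
Note that $\|u\|_1=\max\{\|u\|_0,\Lip(u)\}$. Since $t\,u^{[1]}(x,y,ts)=u^{[1]}(x,ty,s)$ (see \cite[\S1]{FIN}), the differentiability of $u^{[1]}$ can be tested on $\bO^{2n+1}$. Hence $C^\infty(\bO^n,\K^d)$ is complete for the norms $\|.\|_k$.

\begin{la}\label{norms}
The following hold for smooth maps $u$ and $v$.
\begin{itemize}
\item[\rm(a)] If $\|v\|_k\leq1$, then $\|u\circ v\|_k\leq\|u\|_k$. The norms $\|.\|_k$ are submultiplicative, and $\|P\|_k\leq|P|$ for polynomials.
\item[\rm(b)] If $r\leq s$, then $\|u\|_{k,r}\leq\|u\|_{k,s}\leq\|u\|_k\leq r^{-k}\|u\|_{k,r}$.
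\item[\rm(c)] For $a\in\bO^n$ and $N\in\N$, we have
\[
u(a+z)=\sum_{|\alpha|<N}c_\alpha z^\alpha+\sum_{|\alpha|=N}z^\alpha u_\alpha(z),
\]
where $|c_\alpha|\leq\|u\|_{|\alpha|}$ and $\|u_\alpha\|_k\leq\|u\|_{k+N}$. The Taylor coefficients $c_\alpha$ depend smoothly on $a$.
\item[\rm(d)] $\|u\|_k\leq C_k\max\{r^{-k}\|u\|_0,\ r\|u\|_{2k+1}\}$ for all $r$.
\item[\rm(e)] $\|u\|_{k,r}\leq\max\{\|u\|_0,r\|u\|_{k+1}\}$ and $[u]_{k,r}\leq\max\{\Lip(u),r\|u\|_{k+2}\}$.
\item[\rm(f)] If $[v]_{k,r}\leq L\in|\K^\times|$ and $Lr\leq1$, then $\|u\circ v\|_{k,r}\leq\|u\|_{k,Lr}$ and $[u\circ v]_{k,r}\leq L[u]_{k,Lr}$.
\end{itemize}
\end{la}
\begin{proof}
(a) The first claim follows by induction from the chain rule
\[
(u\circ v)^{[1]}(x,y,t)=u^{[1]}(v(x),v^{[1]}(x,y,t),t).
\]
For polynomials, use $|P^{[1]}|\leq|P|$. For products, scale both factors to norm $1$ and compose with the multiplication map.

(b) The first two inequalities follow from (a). The last follows by induction from $\|u^{[1]}\|_{k-1,r}\leq r^{-1}\|u\|_{k,r}$, which we check on each $r$-ball in $\bO^{2n+1}$. If $|t|\leq r$ on the ball, then
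\[
u^{[1]}(a+\ve x',y,\ve t')=\ve^{-1}\big(u(a+\ve\,\sbull)\big)^{[1]}(x',y,t'),
\]
and (a) applies. Otherwise, the rescaled function $1/t$ has norm at most $1/r$, by the geometric series. By (a), the rescaled functions $u(x+ty)$ and $u(x)$ have $\|.\|_{k-1}$-norm at most $\|u\|_{k-1,r}$.

(c) Iterate the formula
\[
u(a+z)=u(a)+\sum_iz_i\,u^{[1]}\big(a+(z_1,\ldots,z_{i-1},0,\ldots,0),e_i,z_i\big).
\]

(d) By (c), $u(a+\ve\,\sbull)$ differs from a polynomial of degree $\leq k$ by at most $r^{k+1}\|u\|_{2k+1}$ in $\|.\|_k$. On such polynomials, the Gauss norm is equivalent to $\|.\|_0$. Now use (b).

Finally, (e) follows from (c), and (f) from (a).
\end{proof}

Part (d) has two immediate consequences.
\begin{la}\label{sum}
{\rm(a)} A bounded sequence which converges uniformly converges in $C^\infty(\bO^n,\K^d)$.

{\rm(b)} Let $\|u_i\|_k\leq C_k^{i+1}$ for all $i,k$, and $\|u_i\|_0=O(\eta^i)$ for each $\eta>0$. Then $\|u_i\|_k=O(\eta^i)$ for all $k$ and $\eta$, whence $\sum_iu_i$ is smooth.\Punkt
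\end{la}

We write $O(\rho^\infty)$ for a quantity which is $O(\rho^N)$ for all $N$. A smooth map is \emph{flat along} a vector subspace $V$ if it is $O(\rho^\infty)$ at distance $\rho$ from $V$. It is \emph{flat} if this holds for $V=\{0\}$, i.e., if its Taylor series at $0$ vanishes. We often apply Lemma~\ref{sum}\,(b) to the restrictions of a function to the spheres $|x|=|\pi|^i$. We also need Borel's lemma with parameters.

\begin{la}\label{borel}
For $j\in\N$, let $u_j(x)(y)$ be a homogeneous polynomial of degree $j$ in $y$ whose coefficients are smooth in $x\in\bO^l$. For suitable radii $r_j$, the series $U:=\sum_j\one_{\{|y|\leq r_j\}}u_j$ converges in $C^\infty$, and $U-\sum_{j\leq J}u_j=O(|y|^{J+1})$ for each $J$.
\end{la}
\begin{proof}
By Lemma~\ref{norms}\,(b), the $j$-th term has $\|.\|_{j-1}$-norm at most $r_j\|u_j\|_{j-1}$. Make this $\leq 2^{-j}$. The last claim then follows from Lemma~\ref{norms}\,(c).
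\end{proof}

\subsection*{Iterates of isometries}
\begin{la}\label{iso}
Let $F$ range through a bounded set of smooth isometries of $\bO^n$, and $M$ through a bounded set of smooth maps $\bO^n\to\GL_d(\bO)$.
\begin{itemize}
\item[\rm(a)] The iterates $F^i$, $i\in\Z$, form a bounded set. The operators $Tu:=M\cdot(u\circ F)$ satisfy $\|T^iu\|_{k,r}\leq C_k\|u\|_{k,r}$ for all $i\geq0$ and all $r$.
\item[\rm(b)] If $\car\K=0$, there is $m\in\N$ with $\Lip(F^m-\id)<|p|$ for all $F$. For any such $m$ and all $i\in\N$, we have $\Lip(F^{mi}-\id)<|p|$ and
\[
|F^{mi}(x)-x|=|i|\,|F^m(x)-x| .
\]
\end{itemize}
\end{la}
\begin{proof}
(a) By Lemma~\ref{norms}\,(e), there is $r_k$ such that $[F]_{k,r}\leq1$ and $\|M\|_{k,r}\leq1$ for $r\leq r_k$. For these $r$ and $i\geq0$, part (f) gives $[F^i]_{k,r}\leq1$ and $\|T^iu\|_{k,r}\leq\|u\|_{k,r}$. Larger radii are covered by part (b) of the same lemma. Isometries permute the finitely many $r$-balls, so $F^{j!}\to\id$ uniformly, at a rate independent of $F$. Thus $F^{-i}=\lim_jF^{j!-i}$, and Lemma~\ref{sum}\,(a) applies.

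(b) By Lemma~\ref{norms}\,(d), we can take $m=j!$ with $j$ large. Let $G:=F^m$. Since $G^i-\id=\sum_{l<i}(G-\id)\circ G^l$, we have $\Lip(G^i-\id)<|p|$ and
\[
|G^i(x)-x-i\,(G(x)-x)|\leq\Lip(G-\id)\,|G(x)-x| .
\]
This proves the formula when $|i|\geq|p|$. For general $i$, factor $i$ into primes.
\end{proof}

\section{Equations over an isometry}\label{seccoh}
In this section, $\car\K=0$. We study the equation $(T-1)u=v$. We can always replace $T$ by a power, because
\begin{equation}\label{power}
T^q-1=(T-1)(1+T+\cdots+T^{q-1}).
\end{equation}

\subsection*{Isometries without periodic points}
On a small ball, a suitable iterate of the isometry is almost a translation by a vector as long as the radius. For a translation, polynomial right hand sides can be summed explicitly. This is why no small divisors occur in the next result.

\begin{prop}\label{core}
Let $m\in\N$ and $c>0$. Let $\cF$ be a bounded set of pairs $(R,M)$, where $R$ is a smooth isometry of $\bO^n$ such that
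\begin{equation}\label{free}
\Lip(R^m-\id)<|p|\quad\mbox{and}\quad|R^m(x)-x|\geq c\ \mbox{ for all $x$,}
\end{equation}
and $M\colon\bO^n\to\GL_d(\bO)$ is smooth with $\Lip(M)\leq1$. Put $Tu:=M\cdot(u\circ R)$. For each smooth $v$, there is a smooth $u$ with $(T-1)u=v$ and
\[
\|u\|_k\leq C_k\|v\|_{4k+12}\quad\mbox{for all $k$,}
\]
where $C_k$ is independent of $v$ and of $(R,M)\in\cF$.
\end{prop}
\begin{proof}
All constants will be uniform on $\cF$. The maps $F(x,w):=(R(x),wM(x))$, with $w$ a row vector, form a bounded set of isometries of $\bO^{n+d}$. Their iterates are $F^i(x,w)=(R^i(x),wM_i(x))$, where $T^iu=M_i\cdot(u\circ R^i)$. By (\ref{power}) and Lemma~\ref{iso}, we may assume, after decreasing $c$, that $m=1$ and $\Lip(F-\id)<|p|$.

\emph{Step 1: approximate solutions.} For $q=p^l$ and $r=|q|$, we construct a linear operator $S_r$ such that, for all $k$, $N$ and $s\geq r$,
\begin{eqnarray}
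\|S_rv\|_{k,r}&\leq&C_k\,r^{-1}\|v\|_0,\label{S1}\\
\|v-(T-1)S_rv\|_0&\leq&C_N\,r^{-1}(r/s)^N\|v\|_{N,s}.\label{S2}
\end{eqnarray}
By Lemma~\ref{iso}, $\|F^q-\id\|_0\leq r$. Hence $\Lip(F^q-\id)=O(r^{1/2})$ by Lemma~\ref{norms}\,(d), and $R^q$ preserves each $r$-ball $a+q\bO^n$. In the coordinate $x=a+qy$, the operator $T^q$ takes the form $\tilde Tz=\tilde M\cdot(z\circ\tilde R)$. The vector $e:=\tilde R(0)=q^{-1}(R^q(a)-a)$ satisfies $c\leq|e|\leq1$. Taylor's formula shows:
\begin{itemize}
\item[$(*)$] For each $N$, the maps $\tilde R$ and $\tilde M$ are uniformly within $O(r^N)$ of polynomials of degree $\leq N$ which differ from $y+e$ and $I$, respectively, by $O(r^{1/2})$ in the Gauss norm.
\end{itemize}
Let $T_ez:=z(\sbull+e)$. Choose linear coordinates in which $e$ is the first basis vector. Summation by Bernoulli polynomials gives a right inverse $\Sigma_e$ of $T_e-1$ on polynomials. It raises the degree by one, and its norm on polynomials of degree $\leq D$ is bounded in terms of $D$ and $c$.

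Let $\Pi_D$ be a continuous projection of $C(\bO^n,\K^d)$ onto the polynomials of degree $\leq D$, given by interpolation. Put $J:=\Sigma_e\Pi_D$. Then $|Jz|\leq\Gamma_D\|z\|_0$ for some $\Gamma_D\geq1$ independent of $e$. Choose $D=D(r)\in\N_0$ tending to infinity as $r\to0$, so slowly that $\Gamma_D^D\leq r^{-1}$. Set
\[
Q:=1-(\tilde T-1)J,\qquad Z:=J\sum_{i<D}Q^i.
\]
Then $\|Qz\|_0\leq\Gamma_D\|z\|_0$, $\,|Zz|\leq r^{-1}\|z\|_0$ and $(\tilde T-1)Z=1-Q^D$. Apply $Z$ on each $r$-ball, and let $S_r:=(1+T+\cdots+T^{q-1})Z$. Now (\ref{S1}) follows from Lemma~\ref{iso}\,(a). Moreover, $v-(T-1)S_rv=Q^Dv$ on each ball.

It suffices to prove (\ref{S2}) for $r$ small in terms of $N$, since the remaining radii can be absorbed in $C_N$. On a rescaled $r$-ball, $v$ is within $(r/s)^N\|v\|_{N,s}$ of a polynomial $P$ of degree $<N$ with $|P|\leq\|v\|_{N,s}$. As $Q^D$ has norm at most $r^{-1}$, we only need to show that
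\begin{equation}\label{QD}
\|Q^DP\|_0\leq C_Nr^{N-1}|P|.
\end{equation}
For a polynomial $P'$ of degree $\leq D$, we have $QP'=-(\tilde T-T_e)\Sigma_eP'$. By $(*)$, this is uniformly within $Cr^N|P'|$ of a polynomial $P''$ with $|P''|\leq Cr^{1/2}|P'|$. Here $C$ and $\deg P''$ are bounded in terms of $N$ and $\deg P'$. If $D$ is large in terms of $N$, we can repeat this $2N$ times, starting from $P$. The last polynomial and all $2N$ error terms are $O(r^N|P|)$. The remaining powers of $Q$ enlarge them by at most $r^{-1}$. This proves (\ref{QD}).

\emph{Step 2: iteration.} Put $r_l:=|p|^{2^l}$, $v_0:=v$ and, for $l\geq1$,
\[
u_l:=S_{r_l}v_{l-1},\qquad v_l:=v_{l-1}-(T-1)u_l.
\]
By (\ref{S1}), $\|v_l\|_{k,r_l}\leq C_kr_l^{-1}\|v_{l-1}\|_{k,r_{l-1}}$. Hence
\[
\|v_l\|_{k,r_l}\leq C_k^lr_l^{-2}\|v\|_k\leq C_k'r_l^{-3}\|v\|_k.
\]
Inserting this into (\ref{S2}) with $s=r_{l-1}=r_l^{1/2}$, we get $\|v_l\|_0\leq C_N''r_l^{(N-5)/2}\|v\|_N$. For $N=4k+12$, it follows that
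\[
\|u_{l+1}\|_k\leq C_kr_l^{-2k-2}\|v_l\|_0\leq C_k'''r_l\|v\|_{4k+12}.
\]
Thus $u:=\sum_lu_l$ is smooth and satisfies the asserted bounds. Since $v_l\to0$, we have $(T-1)u=v$.
\end{proof}

\subsection*{Isometries with a fixed point}
\begin{defn}
A smooth isometry $f$ of $\bO^n$ with $f(0)=0$ is \emph{admissible} if there are $m,N\in\N$ and $c>0$ such that $\Lip(f^m-\id)<|p|$ and $|f^m(x)-x|\geq c|x|^N$ on $\bO^n$.
\end{defn}
Positive iterates of admissible maps are admissible, by Lemma~\ref{iso}\,(b). Fix a radius $r_0<c$ and cut each sphere $|x|=\rho$ into balls of radius $r:=r_0\rho^N$. For such a ball $B=a+\ve\bO^n$, let $q=q(B)\in\N$ be minimal with $f^q(B)=B$. We call
\[
R(y):=\ve^{-1}(f^q(a+\ve y)-a)
\]
the \emph{return map} of $B$.

\begin{la}\label{return}
The return maps, for all $\rho$ and $B$, form a bounded set of isometries satisfying {\rm(\ref{free})} with $|mp|$ in place of $c$.
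\end{la}
\begin{proof}
Boundedness and the first half of (\ref{free}) follow from Lemma~\ref{iso}, since $R(y)=R(0)+(f^q)^{[1]}(a,y,\ve)$. For $x\in B$, we have $\delta:=|f^m(x)-x|>r$. Choose $l\geq1$ with $|p|r<|p|^l\delta\leq r$. Then $f^{mp^l}(B)=B$, so $q$ divides $mp^l$. Hence $|f^{qm}(x)-x|=|q|\delta\geq|mp|\,r$.
\end{proof}

\begin{prop}\label{flatlin}
Let $f$ be admissible. Let $M_0$ be a block diagonal matrix whose blocks have the form $\pi^aU$, with $a\in\Z$ and $U$ invertible over $\bO$. Let $M:=(I+Y)M_0$, where $Y$ is a smooth matrix function with $\|Y\|_0<1$. For each flat $v$, the equation $M\cdot(u\circ f)-u=v$ has a flat smooth solution on $\bO^n$.
\end{prop}
\begin{proof}
Write $Tu:=M\cdot(u\circ f)$. Assume first that only one exponent $a$ occurs. If $a>0$, take $u=-\sum_{i\geq0}T^iv$. If $a<0$, take $u=\sum_{i\geq1}T^{-i}v$. These series converge in $C^\infty$ by Lemma~\ref{iso}\,(a), and $u$ is flat because $f$ preserves spheres.

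If $a=0$, choose $r_0$ so that also $r_0\Lip(M)\leq1$. The matrices $M_i$ occurring in $T^i$ form a bounded set, and $\Lip(M_i)\leq\Lip(M)$. By Lemma~\ref{return}, Proposition~\ref{core} applies uniformly to the rescaled operators $T^{q(B)}$ on the balls $B$. We obtain smooth functions $z_B$ supported in $B$ with $(T^{q(B)}-1)z_B=\one_Bv$. Since $v$ is flat, Lemma~\ref{norms}\,(b) and (c) give $\|z_B\|_k=O(\rho^\infty)$ for each $k$. Thus
\[
u:=\sum_B\ \sum_{i<q(B)}T^iz_B
\]
is a flat smooth solution.

In general, we use induction on the number of exponents. Write $M_0=M_1\oplus M_2$ with $|M_2|\,|M_1^{-1}|<1$, and split $Y$ into blocks $Y_{ij}$ accordingly. Consider the equation
\begin{equation}\label{ricc}
P=Y_{21}+(I+Y_{22})P^\sharp-P(Y_{11}+Y_{12}P^\sharp),\qquad P^\sharp:=M_2(P\circ f)M_1^{-1}.
\end{equation}
Given $k$, choose $r$ with $\|Y\|_{k,r}<1$ and $[f]_{k,r}\leq1$. The right hand side is then a contraction of the unit ball of $\|.\|_{k,r}$. So the iterates of $P=0$ converge in $C^\infty$ to a solution, and $\|P\|_0<1$. Put $G:=\left(\begin{smallmatrix}I&0\\P&I\end{smallmatrix}\right)$. The substitution $u=G\tilde u$ replaces $M$ by
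\[
G^{-1}M\,(G\circ f)=G^{-1}(I+Y)\begin{pmatrix}I&0\\P^\sharp&I\end{pmatrix}M_0=:(I+\tilde Y)M_0.
\]
Here $\|\tilde Y\|_0<1$, and $\tilde Y_{21}=0$ by (\ref{ricc}). By induction, we can solve for the second component of $\tilde u$ and then for the first.
\end{proof}

\begin{prop}\label{neutral}
Let $f$ and $g$ be admissible with the same $m,N,c$, and let $f-g$ be flat. Then $h\circ f=g\circ h$ for a smooth germ $h$ such that $h-\id$ is flat.
\end{prop}
\begin{proof}
On the sphere $|x|=\rho$, we have $|f^i-g^i|=O(\rho^\infty)$ uniformly in $i\geq0$, by the ultrametric inequality. For small $\rho$, the maps $f$ and $g$ therefore permute the balls $B$ in the same way, and their return maps satisfy $\|R_f-R_g\|_0=O(\rho^\infty)$.

Let $R_0(y)=Ly+e$ be the affine part of $R_f$ at $0$. Then $L\in\GL_n(\bO)$ and $\|R_f-R_0\|_k=O(r)$ for all $k$. Using Proposition~\ref{core} with $M=L^{-1}$, solve
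\[
u\circ R_f-Lu=R_0-R_f,
\]
and put $\Psi_f:=\id+u$. Next solve
\[
w\circ R_g-Lw=\Psi_f\circ R_f-\Psi_f\circ R_g,
\]
and put $\Psi_g:=\Psi_f+w$. The last right hand side is bounded in every norm and uniformly $O(\rho^\infty)$. By Lemma~\ref{norms}\,(d), it is $O(\rho^\infty)$ in every norm. Thus $\|u\|_k=O(r)$ and $\|w\|_k=O(\rho^\infty)$. For small $\rho$, the maps $\Psi_f$, $\Psi_g$ form a bounded set of isometries, and
\[
\Psi_f\circ R_f=R_0\circ\Psi_f,\qquad\Psi_g\circ R_g=R_0\circ\Psi_g .
\]
Hence $\Psi_g^{-1}\circ\Psi_f$ corresponds to a map $h_B\colon B\to B$ with $h_B\circ f^q=g^q\circ h_B$.

Choose one ball $B$ from each cycle, and define $h:=g^i\circ h_B\circ f^{-i}$ on $f^i(B)$ for $0\leq i<q$. Set $h(0):=0$. Then $h\circ f=g\circ h$ near $0$. On the sphere of radius $\rho$, we have $|h-\id|=O(\rho^\infty)$, and $\|h-\id\|_{k,r}\leq C_k$ by Lemma~\ref{iso}\,(a). By Lemmas \ref{norms}\,(b) and \ref{sum}\,(b), $h-\id$ is smooth and flat.
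\end{proof}

\section{Smooth conjugacy of germs}\label{secsmooth}
All germs in this section are germs at $0$ of smooth diffeomorphisms of $\K^n$ fixing $0$. A \emph{formal conjugacy} from $f$ to $g$ is an invertible formal power series which conjugates their Taylor series.

\begin{thm}[Smooth Conjugacy Theorem]\label{main}
If $\car\K=0$, the following are equivalent for a germ $f$:
\begin{itemize}
\item[\rm(a)] For each $m\in\N$, there are $c,N>0$ with $|f^m(x)-x|\geq c|x|^N$ near $0$.
\item[\rm(b)] Each germ which is formally conjugate to $f$ is smoothly conjugate to $f$.
\item[\rm(c)] Each formal conjugacy from $f$ to a germ $g$ is the Taylor series of a smooth conjugacy.
\end{itemize}
\end{thm}
{\bf Strategy of the proof.} For (a)$\Rightarrow$(c), we first conjugate $f$ and $g$ on their centre manifolds. We then match all derivatives transverse to these manifolds. It is essential that Proposition~\ref{flatlin} solves the infinitely many resulting equations on one and the same ball. The remaining error is removed with the help of the hyperbolic directions.\\[3mm]
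Let $A:=f'(0)$. Decompose $\K^n$ into $A$-invariant subspaces according to the absolute values of the eigenvalues. Grouping the values $<1$, $=1$ and $>1$ gives
\[
\K^n=E_s\oplus E_c\oplus E_u,\qquad x=(x_s,x_c,x_u).
\]
Put $E_{cs}:=E_s\oplus E_c$ and $E_{cu}:=E_c\oplus E_u$. Choose $\mu\in\N$ such that the eigenvalues of $A^\mu$ have absolute values in $|\K^\times|$. A linear map whose eigenvalues have absolute value $1$ preserves a lattice. In a suitable basis, $A^\mu$ is therefore block diagonal with blocks $\pi^aU$ as in Proposition~\ref{flatlin}, and $A|_{E_c}$ is an isometry. To \emph{rescale} $f$ means to replace it by $\ve^{-1}f(\ve\,\sbull)$. This makes $\Lip(f-A)$ on $\bO^n$ as small as we wish.

\subsection*{The hyperbolic directions}
\begin{la}\label{straight}
If $f-g$ is flat, there are germs $\Xi_f$, $\Xi_g$ with differential $I$ at $0$ and flat difference, such that $\Xi_f\circ f\circ\Xi_f^{-1}$ and $\Xi_g\circ g\circ\Xi_g^{-1}$ preserve $E_{cs}$ and $E_{cu}$.
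\end{la}
\begin{proof}
Write $A^\mu=A_1\oplus A_2$ on $E_{cs}\oplus E_u$, so that $|A_1|\leq1$ and $|A_2^{-1}|<1$. After rescaling, $f^\mu=A^\mu\circ(\id+F)$ on $\bO^n$, where $F=(F_1,F_2)$ and $\Lip(F)<1$. Consider maps $\varphi$ from the unit ball of $E_{cs}$ to $E_u$ with $\varphi(0)=0$ and $\Lip(\varphi)\leq1$. The operator
\[
(\Gamma_F\varphi)(z):=A_2^{-1}\varphi\big(A_1(z+F_1(z,\varphi(z)))\big)-F_2(z,\varphi(z))
\]
preserves this class and is a contraction for $\|.\|_0$. Its fixed point $\varphi_f$ has a graph $W$ with $f^\mu(W)\sub W$. If $[F]_{k,r}\leq1$, then $\Gamma_F$ preserves the condition $[\varphi]_{k,r}\leq1$, by Lemma~\ref{norms}\,(f). Thus the iterates of $0$ are bounded, and $\varphi_f$ is smooth by Lemma~\ref{sum}\,(a).

As long as an orbit stays in $\bO^n$, the map $f^\mu$ multiplies $|x_u-\varphi_f(x_s,x_c)|$ by at least $|A_2^{-1}|^{-1}$. So $W$ is the set of points whose forward $f^\mu$-orbit stays in $\bO^n$. Since $|f^\mu(x)|\leq|x|$ on $W$, it follows that $f$ itself preserves the germ of $W$.

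Let $G$ and $\varphi_g$ be the corresponding objects for $g$. The contraction estimate is valid on each ball $|z|\leq\rho$ and gives
\[
\sup_{|z|\leq\rho}|\varphi_f-\varphi_g|\leq\sup_{|x|\leq\rho}|F-G| .
\]
Hence $\varphi_f-\varphi_g$ is flat. Comparison with $G=0$ gives $\varphi_f'(0)=0$. Applying all this to the inverse germs, we get graphs of maps $\psi_f,\psi_g\colon E_{cu}\to E_s$ near $0$. Put
\[
\Xi_f(x):=(x_s-\psi_f(x_c,x_u),\ x_c,\ x_u-\varphi_f(x_s,x_c)),
\]
and define $\Xi_g$ likewise.
\end{proof}

\begin{la}\label{wave}
If $f$ preserves $E_{cs}$ and $f-g$ is flat along $E_{cs}$, then $h\circ f=g\circ h$ for a germ $h$ such that $h-\id$ is flat. The same holds with $E_{cu}$ in place of $E_{cs}$.
\end{la}
\begin{proof}
Rescale, and extend $f$ and $g$ by $A$ outside $\bO^n$. We obtain diffeomorphisms of $\K^n$. The $E_u$-component of $f-A$ vanishes on $E_{cs}$ and has a small Lipschitz constant. Using a norm on $E_u$ in which $A^{-1}$ contracts, we get $|(f^{-j}(x))_u|\leq C\kappa^j|x_u|$ for some $\kappa<1$.

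Let $L\geq1$ in $|\K^\times|$ be a Lipschitz constant for $f^{-1}$ and $g$, and put $h_j:=g^j\circ f^{-j}$. For $x\in\bO^n$ and $z:=f^{-j-1}(x)$, we have
\[
|h_{j+1}(x)-h_j(x)|\leq L^j|g(z)-f(z)|\leq C_NL^j\kappa^{Nj}|x_u|^N\quad\mbox{for all $N$.}
\]
There is $r_k$ such that $[f^{-1}]_{k,r}\leq L$ and $[g]_{k,r}\leq L$ for $r\leq r_k$. Lemma~\ref{norms}\,(f) gives $[h_j]_{k,r}\leq L^{2j}$ for $r=r_kL^{-2j}$, whence $\|h_j|_{\bO^n}\|_k\leq C_k^{j+1}$. By Lemma~\ref{sum}\,(b), $h:=\lim h_j$ is smooth on $\bO^n$, and $h-\id$ is flat. Since $h_{j+1}\circ f=g\circ h_j$, it is a conjugacy. For $E_{cu}$, apply this to $f^{-1}$ and $g^{-1}$.
\end{proof}

\subsection*{Proof of Theorem~\ref{main}}
The implication (c)$\Rightarrow$(b) is trivial.

\smallskip\noindent
{\bf (a)$\Rightarrow$(c).} Condition (a) is invariant under smooth conjugacy and flat perturbation. Realize the formal conjugacy by a smooth germ (Lemma~\ref{borel}) and conjugate $g$ with it. We may thus assume that $f-g$ is flat, and we seek a conjugacy whose Taylor series is the identity. By Lemma~\ref{straight}, we may assume that $f$ and $g$ preserve $E_{cs}$ and $E_{cu}$, and hence $E_c$.

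\emph{Step 1: the centre manifold.} After rescaling, the restrictions $f_c$ and $g_c$ to $E_c$ are isometries of its unit ball. Choose $m$ as in Lemma~\ref{iso}\,(b) and rescale again. By (a), both become admissible with the same constants. Proposition~\ref{neutral} gives a conjugacy $h_c$ between them. Conjugating $g$ with $\id\times h_c\times\id$, we achieve that $f=g$ on $E_c$.

\emph{Step 2: the transverse derivatives.} Write points as $(x,y)$ with $x\in E_c$ and $y\in E_h:=E_s\oplus E_u$. Let $\Lambda(x)$ be the map induced by $f'(x,0)$ on $\K^n/E_c=E_h$, and let $\Lambda_\mu(x)$ be the one induced by $(f^\mu)'(x,0)$. Rescale once more, so that on the unit ball of $E_c$ we have $f=g$ and
\begin{equation}\label{near}
|A^{-\mu}(g^\mu)'(x,0)-I|<1,\qquad|A^{-\mu}\Lambda_\mu(x)-I|<1 .
\end{equation}
This ball stays fixed throughout the step.

Let $\cV_j$ be the space of homogeneous polynomial maps $P\colon E_h\to\K^n$ of degree $j$ with $P(E_s)\sub E_{cs}$ and $P(E_u)\sub E_{cu}$, equipped with the Gauss norm. We construct flat maps $u_j$ from the unit ball of $E_c$ to $\cV_j$ such that $H_j(x,y):=(x,y)+\sum_{i=1}^ju_i(x)(y)$ satisfies
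\begin{equation}\label{order}
H_j\circ f-g\circ H_j=O(|y|^{j+1}).
\end{equation}
For $j=0$, this holds by Step 1. Assume it for $j-1$, and let $v(x)(y)$ be the term of degree $j$ in $y$ of $H_{j-1}\circ f-g\circ H_{j-1}$. This difference is flat and preserves $E_{cs}$ and $E_{cu}$. Hence $v$ is a flat map to $\cV_j$. Now (\ref{order}) is equivalent to
\[
u_j(f_c(x))\circ\Lambda(x)-g'(x,0)\circ u_j(x)=-v(x).
\]
This is the equation $(T-1)u_j=-g'(\sbull,0)^{-1}v$, where
\[
(Tu)(x):=g'(x,0)^{-1}\circ u(f_c(x))\circ\Lambda(x).
\]
The operator $T$ acts on $\cV_j$-valued maps, because $\Lambda(x)$ preserves $E_s$ and $E_u$, while $g'(x,0)$ preserves $E_{cs}$ and $E_{cu}$. By (\ref{near}) and the ultrametric inequality,
\[
T^\mu u=(I+Y)M_0\cdot(u\circ f_c^\mu),\quad\mbox{where }\ M_0P:=A^{-\mu}\circ P\circ A^\mu\ \mbox{ and }\ \|Y\|_0<1.
\]
Decompose $\cV_j$ according to the degrees of $P$ in the blocks of $A^\mu$ and the block in which $P$ takes its values. On each summand, $M_0$ is a power of $\pi$ times an isometry. So Proposition~\ref{flatlin} and (\ref{power}) provide $u_j$.

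Let $H:=\id+\sum_j\one_{\{|y|\leq r_j\}}u_j$ be as in Lemma~\ref{borel}. Then $H-\id$ is flat, $H$ preserves $E_{cs}$ and $E_{cu}$, and $H\circ f-g\circ H$ is flat along $E_c$. Replacing $g$ by $H^{-1}\circ g\circ H$, we may assume that $g-f$ is flat along $E_c$.

\emph{Step 3: the remainder.} Put
\[
f_1:=f+\one_{\{|x_s|\leq|x_u|\}}\,(g-f).
\]
On the set $|y|=\rho$, the indicator function is constant on balls of radius $|\pi|\rho$. Hence $f_1$ is smooth, by Lemmas \ref{norms}\,(b) and \ref{sum}\,(b). Moreover, $f_1-f$ is flat along $E_{cs}$, and $f_1-g$ is flat along $E_{cu}$. Lemma~\ref{wave} conjugates both $f$ and $g$ to $f_1$, by germs with Taylor series $\id$. This proves (c).

\smallskip\noindent
{\bf (b)$\Rightarrow$(a).} Suppose that (a) fails, and let $m$ be the least exponent for which it does. We construct two flat perturbations of $f$ which are not conjugate to each other. Fix a countable dense subfield $\K_0\sub\K$.

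By Lemma~\ref{norms}\,(b) and (c), the locally polynomial maps with coefficients in $\K_0$ are dense in $C^\infty$. Approximate $f$ by such a map on the sphere $|x|=|\pi|^i$, to within $|\pi|^{i^2}$ in $\|.\|_i$, for each large $i$. This gives a flat perturbation $g_0$ of $f$. Let $x\neq0$ be a fixed point of $g_0^m$ near $0$ such that $1$ is not an eigenvalue of $(g_0^m)'(x)$. Then $x$ is a non-degenerate zero of a polynomial system over $\K_0$. Hence $x$ and $\det(g_0^m)'(x)$ are algebraic over $\K_0$.

Next, choose points $x_i\neq0$ whose norms $\rho_i$ decrease rapidly to $0$, with $|f^m(x_i)-x_i|\leq\rho_i^i$. The points $x_i,\ldots,f^{m-1}(x_i)$ have norms comparable to $\rho_i$. By minimality of $m$, their mutual distances exceed $\rho_i^N$ for some fixed $N\geq2$. On the ball of radius $\rho_i^N$ around $z_i:=f^{m-1}(x_i)$, add to $f$ the affine map
\[
z\mapsto x_i-f^m(x_i)+L_i(z-z_i),\qquad|L_i|\leq\rho_i^i .
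\]
This term has $\|.\|_k$-norm at most $\rho_i^{i-Nk}$. We thus obtain a flat perturbation $g_1$ of $f$ with $g_1^m(x_i)=x_i$ for large $i$. As $L_i$ varies, $(g_1^m)'(x_i)$ fills an open set of matrices. Choose it without the eigenvalue $1$ and with determinant transcendental over $\K_0$. Then $g_0$ and $g_1$ are not $C^1$-conjugate, so (b) fails.\Punkt

\section{Analytic linearization}\label{secan}
Now $\K$ is any complete valued field, archimedean or not, and $\lambda\in\K^n$ satisfies $|\lambda_i|=1$ for all $i$. For $\gamma\in\Z^n$, put
\[
\delta(\gamma):=|\lambda^\gamma-1|,\qquad\deg\gamma:=\gamma_1+\cdots+\gamma_n .
\]
Note that $\delta(\gamma\pm\gamma')\leq\delta(\gamma)+\delta(\gamma')$. Let $\cN$ be the set of vectors $\alpha-e_j$ with $\alpha\in\N_0^n$ and $\deg\alpha\geq2$. We call $\lambda$ \emph{non-resonant} if $\delta>0$ on $\cN$. With $\omega(l):=\min\{\delta(\gamma)\colon\gamma\in\cN,\ \deg\gamma\leq l\}$, \emph{Bruno's condition} reads
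\begin{equation}\label{bruno}
\sum_{l\geq1}l^{-2}\log(1/\omega(l))<\infty .
\end{equation}
By monotonicity of $\omega$, this is equivalent to the usual dyadic form.

\begin{defn}\label{defS}
For $t\geq0$ and $\theta\in\R^n$, let $b_t(\theta)$ be the largest value of $1/\deg\gamma$ among the $\gamma\in\cN$ such that
\begin{equation}\label{small}
\gamma/\deg\gamma=\theta\quad\mbox{and}\quad\delta(\gamma)\leq(\deg\gamma+2)\,e^{-t}.
\end{equation}
If there is no such $\gamma$, put $b_t(\theta):=0$. Consider a finite probability space, a random vector $\Theta$ with values in $[-1,2]^n$, and partitions $\cP_t$ of the space which become coarser as $t$ increases. Put $\Theta_t:=\bE(\Theta\,|\,\cP_t)$. Taking the supremum over all such data, we define
\[
S(\lambda):=\sup\int_0^\infty\bE\,b_t(\Theta_t)\,dt .
\]
\end{defn}

\begin{thm}[Analytic Linearization Theorem]\label{analytic}\hfill
\begin{itemize}
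\item[\rm(a)] If $\lambda$ is non-resonant and $S(\lambda)<\infty$, then every analytic germ fixing $0$ with linear part $\diag(\lambda)$ is analytically linearizable.
\item[\rm(b)] Bruno's condition implies $S(\lambda)<\infty$.
\item[\rm(c)] If $\K=\C$ or $\Q_p$ and $n\geq2$, there is a non-resonant $\lambda$ with $S(\lambda)<\infty$ which violates Bruno's condition.
\end{itemize}
\end{thm}

\subsection*{Proof of (a) and (b)}
(a) Write the germ as $\diag(\lambda)+F$. Its formal linearization $h=\id+\cdots$ is determined by
\[
(\lambda^\alpha-\lambda_j)\,h_{j,\alpha}=(F_j\circ h)_\alpha\qquad(\deg\alpha\geq2).
\]
Iterating this relation expresses $h_{j,\alpha}$ as a sum over rooted trees. Each vertex $v$ carries a monomial $x^\nu$ of some component $F_i$, and we put $\gamma_v:=\nu-e_i\in\cN$. Each factor $x_l$ of this monomial is either left free or replaced by a subtree whose root belongs to $F_l$.

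For a connected set $P$ of vertices, put $\gamma(P):=\sum_{v\in P}\gamma_v$. Then $\gamma(P)=\alpha'-e_i\in\cN$, where $i$ is the component of the top vertex of $P$, and $\alpha'$ counts the factors not occupied by vertices of $P$. Let $\Gamma_v$ be the value of $\gamma(P)$ for the full subtree with root $v$. The absolute value of a tree is that of the product of its coefficients of $F$, divided by $\prod_v\delta(\Gamma_v)$. We claim that
\begin{equation}\label{tree}
\sum_v\log^+(1/\delta(\Gamma_v))\leq S(\lambda)\,D,\qquad D:=\sum_v\deg\gamma_v=\deg\alpha-1.
\end{equation}

Give the vertex $v$ the probability $\deg\gamma_v/D$, and let $\Theta(v):=\gamma_v/\deg\gamma_v$. For $t\geq0$, call $v$ \emph{marked} if $\delta(\Gamma_v)\leq e^{-t}$. Delete the edge from each marked vertex to its parent, and let $\cP_t$ be the resulting partition into connected pieces. It becomes coarser as $t$ increases. On a piece $P$, we have $\Theta_t=\gamma(P)/\deg\gamma(P)$.

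Each marked vertex $v$ is the top of a piece $P$. The vertices $v_1,\ldots,v_s$ hanging directly below $P$ are marked, and $s\leq\deg\gamma(P)+1$. Since $\gamma(P)=\Gamma_v-\sum_i\Gamma_{v_i}$, we get $\delta(\gamma(P))\leq(\deg\gamma(P)+2)e^{-t}$. Hence $b_t(\Theta_t)\geq1/\deg\gamma(P)$ on $P$. As $P$ has probability $\deg\gamma(P)/D$, there are at most $D\,\bE\,b_t(\Theta_t)$ marked vertices. Integration over $t$ gives (\ref{tree}).

Let $\tilde F$ arise from $F$ by taking absolute values of all coefficients. With $\tilde F$ in place of $F$ and all divisors replaced by $1$, the tree sum is the Taylor series of the solution of $\tilde h=\id+\tilde F\circ\tilde h$. This series converges, by the analytic implicit function theorem. By (\ref{tree}), $|h_{j,\alpha}|\leq e^{S(\lambda)\deg\alpha}\,\tilde h_{j,\alpha}$. So $h$ converges.

(b) If $\gamma$ satisfies (\ref{small}), then $\omega(l)\leq(l+2)e^{-t}$ for all $l\geq\deg\gamma$. Since $1/\deg\gamma=\sum_{l\geq\deg\gamma}1/(l(l+1))$, we obtain
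\[
S(\lambda)\leq\int_0^\infty\sup_\theta b_t(\theta)\,dt\leq\sum_{l\geq1}\frac{\log((l+2)/\omega(l))}{l(l+1)}<\infty .
\]
\Punkt

\subsection*{Proof of (c)}
A bounded martingale has bounded quadratic variation on average, so it cannot visit many separated directions. We therefore arrange for small divisors whose directions keep moving.

For $\K=\C$, let $\bG:=\R/\Z$, with $\|.\|$ the distance to $0$, and $\lambda_j:=e^{2\pi i\xi_j}$. For $\K=\Q_p$, let $\bG:=\Z_p$, with $\|.\|=|.|_p$, and $\lambda_j:=\exp(p^2\xi_j)$. In both cases $\xi\in\bG^n$, and $\delta(\gamma)$ is comparable to $\|\gamma\cdot\xi\|$. Put $\tau:=2$ in the first case and $\tau:=p^2$ in the second. From now on, $|.|$ denotes the ordinary absolute value on $\Z$ and the $\ell^1$-norm on $\Z^n$.

Divide $\N$ into consecutive blocks $I_2,I_3,\ldots$, where $I_m$ has $m$ elements. For $k\in I_m$, put $\beta_k:=m^{-2}$ and choose a non-empty open interval $J_k\sub\,]0,1[$. We do this so that intervals in the block $I_m$ have mutual distances at least $1/(2m)$.

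\begin{la}\label{arith}
There are $\xi\in\bG^2$, $c>0$ and vectors $\gamma_k\in\N^2$ with the following properties, where $q_k:=\deg\gamma_k$ and $\ve_k:=e^{-\beta_kq_k}$:
\begin{itemize}
\item[\rm(i)] the first entry of $\vartheta_k:=\gamma_k/q_k$ lies in $J_k$;
\item[\rm(ii)] $\ve_k\leq\|\gamma_k\cdot\xi\|\leq\tau\ve_k$;
\item[\rm(iii)] $\|\eta\cdot\xi\|\geq c\,e^{-\sqrt{|\eta|}}$ for each $\eta\in\Z^2\setminus\{0\}$ not of the form $j\gamma_k$ with $|j|\leq q_k$.
\end{itemize}
At each stage, $q_k$ can be taken as large as we wish.
\end{la}
\begin{proof}
Call $\xi$ \emph{Diophantine} if $\inf_{\eta\neq0}|\eta|^3\|\eta\cdot\xi\|>0$. Almost every $\xi$ is Diophantine, by the Borel--Cantelli lemma. We construct Diophantine points $\xi^{(k)}$ which satisfy (ii) and (iii) with strict inequalities, relative to $\gamma_1,\ldots,\gamma_k$. Start with any Diophantine $\xi^{(0)}$ and a small $c$. Now let $\xi^{(k)}$ be given. The constants below may depend on $k$ and $\xi^{(k)}$.

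There are primitive $\gamma\in\N^2$ with arbitrarily large degree $q$ which satisfy (i) for $k+1$, and for which $\gamma\cdot\xi'=0$ at some point $\xi'$ within $O(1/q)$ of $\xi^{(k)}$. For $\R/\Z$, every primitive vector in the sector will do. For $\Z_p$, consider the lattice of all $\gamma$ with $\|\gamma\cdot\xi^{(k)}\|\leq p^{-l}$. It contains $p^l\Z^2$. It is not contained in $p\Z^2$, since the quotient of $\Z^2$ by it is cyclic. So it has an element of size $O(p^l)$ in the sector and outside $p\Z^2$. Divide this element by the greatest common divisor of its entries. The result has $\|\gamma\cdot\xi^{(k)}\|=O(1/q)$ and a unit entry, which yields $\xi'$. Finally, $q\to\infty$ as $l\to\infty$, because $\xi^{(k)}$ is Diophantine.

Complete $\gamma$ to a basis $\gamma,\gamma^*$ of $\Z^2$ with $|\gamma^*|=O(q)$, and put $\ve:=e^{-\beta_{k+1}q}$. Choose $\xi$ at random, uniformly for Haar measure, subject to
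\[
\ve<\|\gamma\cdot\xi\|<\tau\ve,\qquad\|\gamma^*\cdot(\xi-\xi')\|\leq q^{-2}.
\]
Then $\xi$ is within $O(1/q)$ of $\xi^{(k)}$. For $0<|\eta|\leq q^{1/5}$, we thus have
\[
\|\eta\cdot\xi\|=(1+O(q^{-1/5}))\,\|\eta\cdot\xi^{(k)}\|.
\]
At $\xi^{(k)}$, the ratio of the two sides of (iii) exceeds $1$ and tends to infinity with $|\eta|$. For large $q$, the earlier conditions (ii) therefore persist, and so does (iii) for $|\eta|\leq q^{1/5}$.

Now let $\eta=u\gamma+w\gamma^*$, so that $|w|\leq q|\eta|$. The probability that $\|\eta\cdot\xi\|\leq x$ is $O(|w|q^2x)$ if $w\neq0$, and $O(|u|x/\ve)$ if $w=0$. Since $\ve\geq e^{-q/4}$, the probability that a remaining instance of (iii) fails is at most a constant times
\[
\sum_{|\eta|>q^{1/5}}q^3|\eta|\,e^{-\sqrt{|\eta|}}+\sum_{u>q}u\,e^{q/4-\sqrt{uq}} .
\]
This tends to $0$ as $q\to\infty$. Hence we can take $\gamma_{k+1}:=\gamma$ and find $\xi^{(k+1)}$ within $2^{-k}$ of $\xi^{(k)}$. The limit of the $\xi^{(k)}$ has the asserted properties.
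\end{proof}

If $n>2$, choose $\xi_3,\ldots,\xi_n$ at random and regard $\gamma_k$ as an element of $\Z^n$. Almost surely, (iii) then holds on $\Z^n$ with a smaller $c$. We take the $q_k$ large, with $q_{k+1}>q_k^2$ and $\beta_kq_k\geq\sqrt{q_k}$. By (ii),
\[
\|j\gamma_k\cdot\xi\|\geq\ve_k/q_k\quad\mbox{for $0<|j|\leq q_k$.}
\]
Together with (iii), this shows that $\lambda$ is non-resonant.

\emph{Bruno's condition fails.} For $l\geq q_k$, we have $\omega(l)=O(\ve_k)$. So the terms $q_k\leq l<2q_k$ contribute at least $\beta_k/8$ to (\ref{bruno}), for large $k$. But $\sum_k\beta_k=\sum_m1/m=\infty$.

\emph{$S(\lambda)$ is finite.} Let $\gamma$ satisfy (\ref{small}). If (iii) applies to $\gamma$, then $t\leq C\sqrt{\deg\gamma}$, because $|\gamma|\leq3\deg\gamma$. Otherwise, $\gamma=j\gamma_k$ with $1\leq j\leq q_k$. Then $\theta=\vartheta_k$ and
\[
t\leq\beta_kq_k+\log(Cq_k^3)\leq2\beta_kq_k.
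\]
Consequently,
\[
b_t(\theta)\leq\frac{C'}{1+t^2}+\sum_k\frac1{q_k}\,\one_{\{\theta=\vartheta_k,\ t\leq2\beta_kq_k\}} .
\]
Let $(\Theta_t)$ be as in Definition~\ref{defS}. Choose $t_k\in[\sqrt{q_k},2\beta_kq_k]$ maximizing $\bP(\Theta_t=\vartheta_k)$, and put $X_k:=\Theta_{t_k}$. Then
\begin{equation}\label{last}
\int_0^\infty\bE\,b_t(\Theta_t)\,dt\leq2C'+\sum_kq_k^{-1/2}+2\sum_k\beta_k\,\bP(X_k=\vartheta_k).
\end{equation}
The $t_k$ increase, so $(X_k)$ is a martingale when read backwards. The second moments $\sigma_k:=\bE\|X_k\|_2^2$ are therefore non-increasing, and they lie in $[0,4n]$.

Let $Z_m$ be the number of $k\in I_m$ with $X_k=\vartheta_k$. Run through $I_m$ backwards and stop at the successive indices where this happens, or at the end of the block when none remain. Between two such indices, the martingale moves by at least $1/(2m)$. By optional stopping, the increments between the stopping times are orthogonal. Hence
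\[
\frac{\bE Z_m-1}{4m^2}\leq\sigma_{\min I_m}-\sigma_{\max I_m}.
\]
The right hand sides have sum at most $4n$. Thus
\[
\sum_k\beta_k\,\bP(X_k=\vartheta_k)=\sum_m\frac{\bE Z_m}{m^2}\leq\sum_m\frac1{m^2}+16n .
\]
So (\ref{last}) is bounded independently of $(\Theta_t)$, and $S(\lambda)<\infty$.\Punkt

\appendix
\section{Appendix: Positive characteristic}\label{app}
If $E_c=\{0\}$, the proof of (a)$\Rightarrow$(c) in Theorem~\ref{main} does not use Section~\ref{seccoh}. Hyperbolic germs thus satisfy (c) in every characteristic. In general, however, characteristic $0$ is needed.

\begin{prop}
Let $\K={\mathbb F}_q((\pi))$ and $\lambda:=1+\pi^2$. There is a smooth germ on $\K$ with Taylor series $\lambda x$ which is not smoothly linearizable.
\end{prop}
\begin{proof}
Put $f(0):=0$ and $f(x):=(\lambda+\pi^{2i^2+1})x$ for $|x|=|\pi|^i$, $i\geq1$. By Lemma~\ref{sum}\,(b), $f$ is smooth, and $f(x)-\lambda x$ is flat. Suppose that $h(\lambda z)=f(h(z))$ for a smooth local diffeomorphism $h$ fixing $0$. Fix a small $z\neq0$, and write $x:=h(z)$, $|x|=|\pi|^i$ and $l:=2i^2+1$. For each power $Q$ of $p$, iteration gives
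\[
h\big((1+\pi^{2Q})z\big)=f^Q(x)=(1+\pi^{2Q}+\pi^{lQ})\,x .
\]
Thus the smooth function $\psi(t):=h(z+tz)-(1+t)x$ satisfies $|\psi(t)|=|x|\,|t|^{l/2}$ along the sequence $t=\pi^{2Q}\to0$. By Taylor's formula, $\psi$ is flat or vanishes to an integral order. As $l$ is odd, this is a contradiction.
\end{proof}
Since $\lambda$ is not a root of unity, this germ satisfies condition (a) of Theorem~\ref{main}, but not (b).

\end{document}
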